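\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\de}{\,\mathrm{d}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1}\hspace{0.5cm}\emph{#2}\par\smallskip\noindent}
\numberwithin{equation}{section}

\begin{document}

\title[Conservative solutions are limits of smooth flows]{Every conservative weak solution of the 2D Euler equations is a limit of smooth flows with vanishing force}
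\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which solutions of the 2D incompressible Euler equations on the torus are limits of smooth Euler or Navier--Stokes flows, when the viscosity tends to zero and both the external force and the error in the initial datum tend to zero in $L^2$. The strong limits are exactly the weak solutions that conserve the kinetic energy. The weak limits are exactly the subsolutions that satisfy the energy inequality. We also prove that any two smooth flows with the same energy and momentum can be joined by a force that is arbitrarily small in $L^1_tL^2_x$.
\end{abstract}

\maketitle

\section{Introduction}
We consider the incompressible Euler equations
\begin{equation}\label{eq:eu}
\begin{cases}
\partial_t v+(v\cdot\nabla)v+\nabla p=0,\\
\dive v=0,\\
v(0,\cdot)=v_0,
\end{cases}
\end{equation}
on the torus $\T=\R^2/\Z^2$. Along a smooth solution the vorticity $\omega=\curl v$ is carried by the particles, and the kinetic energy is constant:
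\begin{equation}\label{eq:cons}
\|v(t)\|_{L^2}=\|v_0\|_{L^2}\qquad\text{for all }t\in[0,T].
\end{equation}
A weak solution is called \emph{Lagrangian} if it has the first property and \emph{conservative} if it has the second. Weak solutions are usually obtained as limits of smooth approximations. The purpose of this paper is to identify all the restrictions that such an origin imposes on them, when the errors of the approximation are measured in the energy norm.

\medskip
DiPerna and Majda \cite{DPM} considered three approximations: exact smooth solutions (ES), vanishing viscosity (VV) and the vortex-blob method (VB). When the initial vorticities converge in $L^p$ with $p>1$, the limits of (ES) and (VV) are Lagrangian \cite{DPL,CS} and conservative \cite{CFLS}. Ciampa, Crippa and Spirito \cite{CCS} proved both properties for (VB) in the plane, and suggested that the three methods are in some sense equivalent. For data that converge only in $L^2$, a limit of (VV) is conservative exactly when the convergence is strong \cite{LMP}; see \cite{JLLN} for the forced case.

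\medskip
These results say that limits have certain properties. Much less is known in the converse direction, although there are many candidate limits. Convex integration gives infinitely many conservative weak solutions with the same datum \cite{DS1}, even for the flat vortex sheet \cite{Sz}. It also gives solutions with $L^p$ vorticity that are not Lagrangian \cite{BCK}. Non-uniqueness among Lagrangian or renormalized solutions has been proved very recently \cite{Ch,Co,HQSZ}.

One would like to know which of these solutions can be observed through smooth flows. The approximation theorems that we know of use approximants which are themselves weak solutions. Every admissible measure-valued solution is generated by weak Euler solutions \cite{SW}, and H\"older Euler flows in three dimensions are inviscid limits of weak, non-Leray, Navier--Stokes solutions \cite{BV}. For smooth approximants the principal known restriction is weak--strong uniqueness \cite{BDS}. It rests on the energy inequality, and it is stable under perturbations of the datum and of the force that are small in $L^2$.

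\medskip
This suggests the following class of approximations.

\begin{defn}\label{def:approx}
Let $v_0\in L^2(\T)$ be divergence-free. A \emph{consistent approximation} with datum $v_0$ is a sequence of smooth divergence-free fields $v^n$ on $[0,T]\times\T$ that solve
\begin{equation}\label{eq:ns}
\partial_t v^n+(v^n\cdot\nabla)v^n+\nabla p^n=\nu_n\Delta v^n+f^n,
\end{equation}
where $0\le\nu_n\to0$ and
\begin{itemize}
\item $f^n\to0$ strongly in $L^2((0,T)\times\T)$,
\item $v^n(0)\to v_0$ strongly in $L^2(\T)$.
\end{itemize}
\end{defn}

The methods (ES) and (VV) correspond to $f^n=0$. The vortex-blob velocity solves the Euler equations with an error that vanishes in $L^\infty_tL^2_x$, and this is how the energy balance is obtained in \cite{CCS}. We describe the limits of consistent approximations completely.
\begin{itemize}
\item A field $v\in C([0,T];L^2)$ is a strong limit if and only if it is a conservative weak solution (Theorem \ref{teo:strong}).
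\item A field $v$ is a weak limit if and only if it is a subsolution satisfying the energy inequality (Theorem \ref{teo:weak}).
\end{itemize}
The new implications are the constructive ones. They require no regularity of $v$, and they hold for every prescribed sequence $\nu_n\to0$, including $\nu_n=0$. The forces can even be made to vanish in $L^\infty_tH^s_x$ for an absolute constant $s>0$. Hence no criterion that is stable under such perturbations can discard a single conservative weak solution.

The same construction gives a controllability theorem. Any smooth flow can be driven to any other one with the same energy and momentum by a force with arbitrarily small $L^1_tL^2_x$ norm (Theorem \ref{teo:control}). This problem goes back to Shnirelman \cite{Sh}, who treated parallel flows and proposed the general statement.

\medskip
A mollified weak solution solves the equations with a force $-\dive R$. The stress $R$ is small, but its divergence is very large in $L^2$. We produce the stress $R$ by means of $m$ thin and fast vortex dipoles. A dipole turns when its two circulations are slightly unbalanced, and in turning it exchanges momentum with the surrounding fluid. Thus the external force does not have to supply momentum: it only has to adjust the circulations. The adjustments for different dipoles have essentially disjoint supports, so their total $L^2$ norm decays like $m^{-1/2}$, up to a logarithm. The dipoles travel over the whole torus, and therefore feel only the total work done by $R$. This is the one place where conservation of the energy is needed.

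The idea of representing a stress by a dipole that sweeps the domain is due to Bru\`e, Colombo and Kumar \cite{BCK}. There the equation for the dipole holds up to an error which is small in a negative norm. Here the error has to be small in $L^2$, so the dipoles must follow their true dynamics. For their cores we use the classical elliptic vortices in a strain field \cite{MS,Ki}. A preliminary step follows the scheme of Nash \cite{Na} and of De Lellis and Sz\'ekelyhidi \cite{DS2}.

\subsection*{Organization of the paper}
Section 2 contains the notations and reduces the problem to smooth flows with a small stress. In Section 3 we construct the dipoles and estimate the resulting force. The limits of consistent approximations are characterized in Section 4, and the controllability theorem is proved in Section 5.

\section{Notations and Preliminaries}

\subsection{Notations}
We write $x^\perp=Jx=(-x_2,x_1)$ and $\nabla^\perp=J\nabla$. The symbol $\|\cdot\|$ stands for the norm of $L^2(\T)$. Norms $C^k$ refer to space and time, and norms $C^k_x$ to space only, uniformly in time. The space $C_w([0,T];L^2)$ consists of the weakly continuous maps, and it is contained in $C([0,T];H^{-1})$.

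Let $G$ be the mean-zero Green function of $\Delta$ on $\T$, let $K=\nabla^\perp G$, and let $K_0(x)=x^\perp/(2\pi|x|^2)$. The difference $K-K_0$ is smooth near the origin. We denote by $\PP$ the orthogonal projection onto divergence-free fields with zero mean. For any field $F$ and any divergence-free field $v$,
\begin{equation}\label{eq:id}
K*\dive F=\PP(F^\perp),\qquad \PP\big((v\cdot\nabla)v\big)=\PP\big(v^\perp\curl v\big).
\end{equation}
A divergence-free field $v$ whose mean is constant in time solves the Euler equations with the force
\[
\F(v):=\partial_tv+\PP\big((v\cdot\nabla)v\big),
\]
which we call its \emph{residual}.

For a field $F$ with zero mean we set
\[
\mathcal RF=\nabla y+\nabla y^T-(\dive y)\Id,\qquad y=G*F.
\]
Then $\mathcal RF$ is symmetric and $\dive\mathcal RF=F$. The operator $\mathcal R$ is bounded from $W^{-1,4}$ to $L^4$ and from $L^4$ to $W^{1,4}$. By the Gagliardo--Nirenberg inequality,
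\begin{equation}\label{eq:antidiv}
\|\mathcal RF\|_{L^\infty}\le C\|F\|_{W^{-1,4}}^{1/2}\|F\|_{L^4}^{1/2}.
\end{equation}

\subsection{Subsolutions}
We use the Euler--Reynolds system
\begin{equation}\label{eq:er}
\partial_tv+\dive(v\otimes v+R)+\nabla p=0,\qquad\dive v=0,
\end{equation}
where $R$ takes values in symmetric matrices. Smooth solutions satisfy
\begin{equation}\label{eq:work}
\F(v)=-\PP\dive R,\qquad \frac12\frac{\de}{\de t}\|v\|^2=\int_{\T}R:\nabla v\de x.
\end{equation}

\begin{defn}
A field $v\in C_w([0,T];L^2)$ with $v(0)=v_0$ is an \emph{admissible subsolution} if \eqref{eq:er} holds in the sense of distributions for some weakly-$*$ measurable family $R(t)$ of positive semidefinite matrix-valued measures such that
\[
\|v(t)\|^2+\tr R(t)(\T)\le\|v_0\|^2\qquad\text{for a.e. }t.
\]
A \emph{strict subsolution with energy $\EE$} is a smooth solution $(v,R)$ of \eqref{eq:er} on $[0,T]\times\T$ such that $R$ is positive definite and $\|v(t)\|^2+\int_{\T}\tr R(t)\de x=\EE$ for all $t$.
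\end{defn}

Every weak solution with $\|v(t)\|\le\|v_0\|$ is an admissible subsolution, with $R=0$.

\begin{lem}\label{lem:moll}
Let $v$ be an admissible subsolution. There are strict subsolutions $(v_\e,R_\e)$ with energy $\|v_0\|^2+\e$ such that $v_\e\to v$ in $C([0,T];H^{-1})$ as $\e\to0$.
\end{lem}
\begin{proof}
Let $\alpha=T/(T+\e)$. The pair $\tilde v(t)=\alpha v(\alpha t)$, $\tilde R(t)=\alpha^2R(\alpha t)$ solves \eqref{eq:er} on $[0,T+\e]$. Denote by $[\,\cdot\,]_\e$ a mollification at scale $\e$ in space and forward in time, with nonnegative kernel, and set
\[
v_\e=[\tilde v]_\e,\qquad S_\e=[\tilde R+\tilde v\otimes\tilde v]_\e-v_\e\otimes v_\e.
\]
This is a smooth solution of \eqref{eq:er} on $[0,T]$. By Jensen's inequality $S_\e\ge0$, and moreover $\|v_\e\|^2+\int\tr S_\e\le\|v_0\|^2$. We take $R_\e=S_\e+c(t)\Id$, where the smooth function $c\ge\e/2$ is determined by the required value of the energy. The convergence follows from $v\in C([0,T];H^{-1})$.
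\end{proof}

\subsection{Reduction to a small stress}
The energy of our dipoles will be the size of the stress multiplied by the logarithm of its higher norms. We therefore need a stress that is small in a quantitative sense. In this subsection $T=1$ and $\lambda$ is a large integer. A family of smooth functions depending on $\lambda$ is \emph{moderate} if each of its $C^k$ norms is bounded by a power of $\lambda$. Constants do not depend on $\lambda$.

\begin{lem}\label{lem:nash}
Let $v$ be a moderate family of divergence-free fields. Fix a smooth function $a$ and $k\in\Z^2\setminus\{0\}$, and let $\tau=k^\perp/|k|$. There are moderate families of divergence-free, mean-zero fields $w$ and of symmetric matrix fields $S$ such that
\[
\partial_tw+\dive(v\otimes w+w\otimes v+w\otimes w)=\dive(a^2\tau\otimes\tau-S)
\]
and, uniformly in time,
\[
\|S\|_{L^\infty}+\|w\|_{H^{-1}}+\big|\|v+w\|^2-\|v\|^2-\|a\|^2\big|\le C\lambda^{-1}.
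\]
\end{lem}
\begin{proof}
Let $\mu$ be an integer power of $\lambda$ with $\mu\ge\lambda(1+\|v\|_{C^4})$, and let $\kappa=(\lambda\mu)^2$. Choose $\chi\in C_c^\infty(-1,1)$ such that the functions $\chi_l(t)=\chi(\mu t-l)$, $0\le l\le\mu$, satisfy $\sum_l\chi_l^2=1$ on $[0,1]$. For $|\mu t-l|\le1$ let $\phi_l$ solve
\[
(\partial_t+v\cdot\nabla)\phi_l=0,\qquad\phi_l(l/\mu,x)=2\pi k\cdot x.
\]
Since the time interval has length at most $2/\mu$, the usual transport estimates show that $\phi_l-2\pi k\cdot x$ is periodic and moderate, and that $\|\nabla\phi_l-2\pi k\|_{C^3_x}\le C/\lambda$. Put $\kappa_l=\kappa$ for even $l$ and $\kappa_l=2\kappa$ for odd $l$, and define
\[
w=\nabla^\perp\psi,\qquad\psi=\sum_l\frac{\sqrt2\,a\chi_l}{2\pi|k|\kappa_l}\sin(\kappa_l\phi_l).
\]
Then $\|w\|_{H^{-1}}\le C/\kappa$ and $|\int v\cdot w|\le C\mu/\kappa$. Moreover,
\[
w=\sqrt2\,a\tau\sum_l\chi_l\cos(\kappa_l\phi_l)+O(\lambda^{-1}).
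\]

We call a field \emph{oscillating} if, at each time, it is the sum of a bounded number of terms $g\cos(\kappa\theta)$ or $g\sin(\kappa\theta)$ with $|\nabla\theta|\ge1$, $\|\nabla\theta\|_{C^2_x}\le C$ and $\|g\|_{C^1_x}\le C\mu$. One integration by parts shows that its $W^{-1,4}$ norm is at most $C\mu/\kappa$.

The field $(\partial_t+v\cdot\nabla)w+(w\cdot\nabla)v$ is oscillating, because the phases are transported. Next, $w\otimes w=a^2(1+h)\,\tau\otimes\tau+O(\lambda^{-1})$, where
\[
h=\sum_l\chi_l^2\cos(2\kappa_l\phi_l)+2\sum_{l,\pm}\chi_l\chi_{l+1}\cos(\kappa_l\phi_l\pm\kappa_{l+1}\phi_{l+1}).
\]
Each term of $h$ has the form $c(t)\cos(\kappa\theta)$, with $\nabla\theta=2\pi nk+O(\lambda^{-1})$ and $1\le|n|\le4$. In the corresponding term of $a^2h\,\tau\otimes\tau$ we replace $\tau\otimes\tau$ by $\nabla^\perp\theta\otimes\nabla^\perp\theta/|\nabla\theta|^2$, and we call $W$ the resulting sum. Thus
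\[
w\otimes w=a^2\tau\otimes\tau+W+S_1,\qquad\|S_1\|_{L^\infty}\le C/\lambda.
\]
Both $\tr W$ and $\dive W$ are oscillating, the latter because $\nabla^\perp\theta\cdot\nabla\theta=0$. The first fact gives the estimate for the energy. By the second, the mean-zero field
\[
F=\partial_tw+\dive(v\otimes w+w\otimes v+W)
\]
is oscillating, and \eqref{eq:antidiv} gives $\|\mathcal RF\|_{L^\infty}\le C\mu\kappa^{-1/2}=C/\lambda$. We take $S=-\mathcal RF-S_1$.
\end{proof}

\begin{prop}\label{prop:small}
Let $(\bar v,\bar R)$ be a strict subsolution with energy $\EE$ on $[0,1]$. There is a moderate family $(v,R)$ of solutions of \eqref{eq:er}, with $v$ having the same mean as $\bar v$, such that uniformly in time
\[
\|R\|_{L^\infty}+\|v-\bar v\|_{H^{-1}}+\big|\|v\|^2-\EE\big|\le C\lambda^{-1}.
\]
\end{prop}
\begin{proof}
Each positive definite matrix lies in the interior of the cone spanned by three linearly independent matrices $\tau\otimes\tau$ with rational directions $\tau$. A quadratic partition of unity on the compact range of $\bar R$ therefore gives a finite sum $\bar R=\sum_ia_i^2\tau_i\otimes\tau_i$, with $a_i$ smooth and $\tau_i=k_i^\perp/|k_i|$. We apply Lemma \ref{lem:nash} once for each $i$. Each application replaces $(v,R)$ by $(v+w,R-a_i^2\tau_i\otimes\tau_i+S)$. The estimates follow since $\sum_i\|a_i\|^2=\int\tr\bar R$.
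\end{proof}

\section{The dipole method}
This section is devoted to the following proposition, which is the main step of the paper.

\begin{prop}\label{prop:dip}
There are absolute constants $c_0,s,C_0,\Lambda_0>0$ with the following property. Let $(v,R)$ be a smooth solution of \eqref{eq:er} on $[0,1]\times\T$. Suppose that $E\in(0,1]$ and the integer $\Lambda\ge\Lambda_0$ satisfy
\begin{gather}
\|R\|_{L^\infty}\le c_0E,\qquad\sup_t\big|\|v(t)\|^2-\|v(0)\|^2\big|\le E,\label{eq:hyp}\\
E^{-1}+\|v\|_{C^{10}}+\|R/E\|_{C^{10}}\le\Lambda.\nonumber
\end{gather}
Then there is a smooth divergence-free field $u$, with the same mean as $v$, such that
\[
\sup_t\|u-v\|^2\le C_0E\log\Lambda,\qquad\sup_t\|\F(u)\|_{H^s}\le\Lambda^{-1/3}.
\]
\end{prop}

\subsection{Description of the method}
Absorbing the trace of $R$ into the pressure, we may assume that $\tr R=0$. For a large integer $A$ we set
\[
\rho=\Lambda^{-A},\qquad m=\Lambda^{A^2},\qquad\Omega=\Lambda^{A^3},\qquad U=\Lambda^{A^4},\qquad r=\Lambda^{-A^5}.
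\]
There will be $m$ dipoles, with speed of order $U$ and cores of radius $r$. They run along nested ellipses of size $\rho$, whose common center drifts over the torus at a rate governed by $\Omega$. We also put
\[
\delta=\frac{\rho}{10m},\qquad\Gamma_0=\Big(\frac{2\pi E}{m}\Big)^{1/2},
\]
so that $\delta\ge m^{-2}$ and $m^{-1}\le\Gamma_0\le1$.

In this section $C$ and the constants in $O(\cdot)$ are absolute and independent of $A$, \emph{also when $C$ is an exponent}. We first take $A$ larger than the finitely many constants that occur, and then $\Lambda_0$ large. In this way $\Lambda^C\rho$, $\rho^{-C}/m$, $m^C/\Omega$, $\Omega^C/U$ and $U^Cr$ are all smaller than $\Lambda^{-2}$.

\medskip\noindent\emph{The ellipses.}
Let $e(\sigma)=(\cos\sigma,\sin\sigma)$. For a matrix $M$ close to $\Id$, let $\tau=Me'/|Me'|$ be the unit tangent to the ellipse $Me(\sigma)$. We denote averages with respect to arc length by
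\[
\langle g\rangle=\Big(\int_0^{2\pi}|Me'|\de\sigma\Big)^{-1}\int_0^{2\pi}g\,|Me'|\de\sigma.
\]
The matrix $\langle\tau\otimes\tau\rangle$ has trace one. Let $M=\Id+B$ with $B$ symmetric and traceless. The first variation of the length vanishes, and that of $\tau\otimes\tau|Me'|$ is
\[
Be'\otimes e'+e'\otimes Be'-(e'\cdot Be')\,e'\otimes e',
\]
whose mean over $\sigma$ is $B-B/4$. Hence $\langle\tau\otimes\tau\rangle=\frac12\Id+\frac34B+O(|B|^2)$. If $c_0$ is small, the inverse function theorem gives a matrix $M(t,y)$, which is a fixed smooth function of $R(t,y)/E$, such that $|M-\Id|\le1/10$ and
\begin{equation}\label{eq:shape}
\langle\tau\otimes\tau\rangle(t,y)=\tfrac12\Id+R(t,y)/E.
\end{equation}
From now on $\tau=\tau(t,y,\sigma)$ and $\langle\cdot\rangle$ refer to this matrix. The $j$-th ellipse, for $1\le j\le m$, is
\[
Z_j(t,\sigma)=c(t)+\rho_jM(t,c(t))e(\sigma),\qquad c(t)=(\Omega t,\Omega^2t),\qquad\rho_j=\rho\,(1+j/m).
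\]
At each time, distinct ellipses are at distance at least $9\delta$.

\medskip\noindent\emph{The trajectories.}
We fix $j$ and drop it from the notation. Let
\[
L=|\partial_\sigma Z|,\qquad h=v(t,Z)-\partial_tZ,
\]
and evaluate $\tau$ at $y=c(t)$. Then $\rho/2\le L\le3\rho$ and $|h|\le\Omega^3$. We solve
\begin{equation}\label{eq:ode}
\begin{cases}
L\dot\sigma=h\cdot\tau+\sqrt{V^2-(h\cdot\tau^\perp)^2},&\sigma(0)=0,\\
\dot V=V\,n\cdot(n\cdot\nabla)v(t,Z),&V(0)=U,
\end{cases}
\qquad n:=\frac{L\dot\sigma\,\tau-h}{V}.
\end{equation}
The first equation says that $|n|=1$. The point $z(t)=Z(t,\sigma(t))$ satisfies
\[
\dot z=v(t,z)+Vn.
\]
The second equation is the law by which a strain changes the speed of a thin dipole.

\medskip\noindent\emph{The corrector.}
Let $\eta\ge0$ be a smooth radial function with integral one, supported in $\{\delta/2\le|x|\le\delta\}$ and obtained by rescaling a fixed profile. We write $\tau_j(t)=\tau(t,c(t),\sigma_j(t))$. The instantaneous and the averaged stresses of the dipoles are
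\begin{align*}
R^\sharp(t,x)&=\frac Em\sum_j\tau_j\otimes\tau_j\;\eta(x-z_j),\\
R^\flat(t,x)&=\frac Em\sum_j\int_{\T}\big\langle\tau\otimes\tau\;\eta\big(x-y-\rho_jM(t,y)e\big)\big\rangle\de y.
\end{align*}
Their difference is absorbed by a corrector $v'$:
\begin{equation}\label{eq:corr}
v'(t)=-\int_0^t\PP\dive(R^\sharp-R^\flat)\de t',\qquad b=v+v'.
\end{equation}

\medskip\noindent\emph{The circulations.}
We fix $j$ again. Write $\dot z-b(t,z)=q\tilde n$ with $q>0$ and $|\tilde n|=1$, and define $\dot\theta$ by $\dot{\tilde n}=\dot\theta\,\tilde n^\perp$. The two vortices are located at
\[
z^+=z,\qquad z^-=z-d\,\tilde n^\perp.
\]
With $D=b(t,z^+)-b(t,z^-)$, the width $d$ and the circulations $\Gamma^\pm$ are defined by
\begin{equation}\label{eq:circ}
\begin{gathered}
\dot d=D\cdot\tilde n^\perp,\qquad d(0)=\frac{\Gamma_0}{2\pi q(0)},\\
\Gamma^-=-2\pi dq,\qquad\Gamma^+=2\pi d\,\big(q+d\dot\theta+D\cdot\tilde n\big).
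\end{gathered}
\end{equation}
We have $K_0(z^+-z^-)=-\tilde n/(2\pi d)$ and
\[
\dot z^-=\dot z-\dot d\,\tilde n^\perp+d\dot\theta\,\tilde n=b(t,z^-)+\big(q+d\dot\theta+D\cdot\tilde n\big)\tilde n.
\]
Therefore the point-vortex equations in the ambient field $b$ hold exactly:
\begin{equation}\label{eq:pv}
\dot z^\pm=b(t,z^\pm)+\Gamma^\mp K_0(z^\pm-z^\mp).
\end{equation}

\medskip\noindent\emph{The cores.}
We now label the $2m$ vortices by an index $i$, and we call $i'$ the partner of $i$. Let
\[
a_i(t,x)=b(t,x)+\Gamma_{i'}K_0(x-z_{i'}),
\]
so that $\dot z_i=a_i(t,z_i)$. The Jacobian matrix of $a_i$ at $z_i$ is traceless, so it equals $JS_i$ with $S_i$ symmetric. Set
\[
\omega_i=\frac{\Gamma_i}{\pi r^2},\qquad H_i=\frac{\Id+4S_i/\omega_i}{\sqrt{\det(\Id+4S_i/\omega_i)}}.
\]
The core is the ellipse $\mathcal D_i=\{x:(x-z_i)\cdot H_i(x-z_i)<r^2\}$, of area $\pi r^2$. We put $\zeta_i=\mathbf 1_{\mathcal D_i}/(\pi r^2)$ and $\eta_i=\eta(\cdot-z_i)$, and we finally define
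\begin{equation}\label{eq:u}
u=b+w,\qquad w=\sum_i\Gamma_iw_i,\qquad w_i=K*(\zeta_i-\eta_i).
\end{equation}
This field will be mollified at the end of the proof.

\subsection{A priori estimates}
The following lemmas show in particular that the objects above are well defined on $[0,1]$.

\begin{lem}\label{lem:avg}
Suppose that $U/3\le V\le3U$ on $[0,t]$. For every smooth function $g(t,y,\sigma)$ on $[0,1]\times\T\times\R/2\pi\Z$,
\[
\Big|\int_0^t\Big(g(t',c(t'),\sigma(t'))-\int_{\T}\langle g\rangle(t',y)\de y\Big)\de t'\Big|\le\frac{\Lambda^C}{\Omega}\|g\|_{C^1}.
\]
\end{lem}
\begin{proof}
The function
\[
\Phi(t,y,\sigma)=\int_0^\sigma\big(g-\langle g\rangle\big)\rho_j|Me'|\de\sigma'
\]
is periodic in $\sigma$, and $\|\Phi\|_{C^1}\le\Lambda^C\|g\|_{C^1}$. We have $L\dot\sigma=V+O(\Omega^3)$ and $\dot V=O(\Lambda V)$. Hence, along the trajectory,
\[
\frac{\de}{\de t}\frac{\Phi}{V}=g-\langle g\rangle+O\big(\Omega^C\|g\|_{C^1}/U\big).
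\]
So we may replace $g$ by $\langle g\rangle$. Next, write $\langle g\rangle-\int\langle g\rangle\de y_2=\partial_{y_2}\Psi$ with $\Psi$ periodic. Then
\[
\frac{\de}{\de t}\Psi(t,c(t))=\Omega^2\partial_{y_2}\Psi+O(\Omega\|\Psi\|_{C^1}).
\]
So we may average in $y_2$, with an error of the stated size. The same argument then applies to $y_1$.
\end{proof}

\begin{lem}\label{lem:speed}
The solution of \eqref{eq:ode} exists on $[0,1]$, and it satisfies $U/3\le V\le3U$ and $|n-\tau|\le1/\Omega$. Moreover,
\[
|\dot V|\le C\Lambda U,\qquad|\ddot V|\le\frac{C\Lambda U^2}{\rho},\qquad|\dot n|+|\dot\tau_j|\le\frac{CU}\rho,\qquad|\ddot n|\le\frac{CU^2}{\rho^2}.
\]
\end{lem}
\begin{proof}
As long as $U/3\le V\le3U$ we have $|n-\tau|\le C\Omega^3/U$ and $|z-c|\le3\rho$. We apply Lemma \ref{lem:avg} to $g=\tau\cdot(\tau\cdot\nabla)v(t,y)$. By \eqref{eq:shape}, \eqref{eq:work} and $\dive v=0$,
\[
\log\frac{V(t)}U=\frac1E\int_0^t\!\!\int_{\T}R:\nabla v\de y\de t'+O(\Lambda^{-1})=\frac{\|v(t)\|^2-\|v(0)\|^2}{2E}+O(\Lambda^{-1}).
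\]
By \eqref{eq:hyp} the right-hand side is less than $1$ in absolute value. A continuity argument gives the existence on $[0,1]$ and the bounds for $V$.

We now regard all quantities as functions of $(t,\sigma,V)$. The derivatives of $\tau$ and $L/\rho$ are $O(1)$ if they are taken in $\sigma$ only, and $O(\Omega^C)$ otherwise. The functions $n-\tau$ and $L\dot\sigma/V-1$ are $O(\Omega^C/U)$, and so are their derivatives with respect to $t$, $\sigma$ and $\log V$ up to order two. It follows that $\dot\sigma=O(U/\rho)$ and $\ddot\sigma=O(U^2/\rho^2)$. The remaining bounds follow by the chain rule.
\end{proof}

\begin{lem}\label{lem:corr}
We have
\begin{gather*}
\|v'\|_{C^3_x}\le\frac{m^C}\Omega,\qquad\|\partial_tv'\|_{C^2_x}\le m^C,\qquad\|\partial_t^2v'\|_{C^0}\le m^CU,\\
\|\dive(R^\flat-R)\|_{C^0}\le\Lambda^C\rho.
\end{gather*}
\end{lem}
\begin{proof}
For fixed $x$ and $|\alpha|\le5$, apply Lemma \ref{lem:avg} to
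\[
g=\partial_x^\alpha\big[\tau\otimes\tau\;\eta(x-y-\rho_jMe)\big],
\]
whose $C^1$ norm is at most $m^C$. This shows that $\int_0^t(R^\sharp-R^\flat)\de t'$ is $O(m^C/\Omega)$ in $C^5_x$. The first bound follows, since $\PP\dive$ maps $C^{k+2}$ to $C^k$. The next two are immediate from \eqref{eq:corr} and Lemma \ref{lem:speed}.

For the last bound, fix $t$, $\sigma$ and $j$. Let
\[
Y(y)=y+\rho_jM(t,y)e(\sigma),\qquad g(y)=\frac{\tau\otimes\tau\,|Me'|}{\int_0^{2\pi}|Me'|\de\sigma}.
\]
The map $Y$ is a diffeomorphism of $\T$, within $\Lambda^C\rho$ of the identity in $C^3$. Since $\delta\le\rho$,
\[
\int_{\T}g(y)\,\eta(\cdot-Y(y))\de y=\eta*\Big(\frac g{\det\nabla Y}\circ Y^{-1}\Big)=g+O(\Lambda^C\rho)\qquad\text{in }C^1.
\]
Integrating in $\sigma$ and using \eqref{eq:shape}, we get $R^\flat=\frac E2\Id+R+O(\Lambda^C\rho)$ in $C^1_x$.
\end{proof}

The next lemma expresses the fact that steering the dipoles is cheap.

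\begin{lem}\label{lem:circ}
On $[0,1]$ we have $C^{-1}\Gamma_0/U\le d\le C\Gamma_0/U$ and $|\tilde n-\tau|\le2/\Omega$. Moreover,
\[
\Gamma^\pm=\pm\Gamma_0\big(1+O(m^C/\Omega)\big),\qquad|\Gamma^++\Gamma^-|\le\frac{m^C}U,\qquad|\dot\Gamma^\pm|\le\frac C{m\rho^2}.
\]
\end{lem}
\begin{proof}
We divide the proof in two steps.

\step{1}{The negative vortex.}
Let $\xi(t)=v'(t,z(t))/V(t)$, so that $q\tilde n=V(n-\xi)$. We have $\dot z=O(U)$ and $\ddot z=O(U^2/\rho)$. Lemmas \ref{lem:speed} and \ref{lem:corr} then give
\[
|\xi|\le\frac{m^C}{\Omega U},\qquad|\dot\xi|\le\frac{m^C}\Omega,\qquad|\ddot\xi|\le m^CU.
\]
Consequently $\tilde n=n+O(|\xi|)$ and
\begin{equation}\label{eq:theta}
|\dot\theta|\le CU/\rho,\qquad|\ddot\theta|\le CU^2/\rho^2.
\end{equation}
From $q=V|n-\xi|$ and the second equation in \eqref{eq:ode},
\[
\frac{\dot q}q=\frac{\dot V}V+O\big(|\dot n||\xi|+|\dot\xi|\big)=n\cdot(n\cdot\nabla)v(t,z)+O(m^C/\Omega).
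\]
On the other hand $\|b\|_{C^3_x}\le C\Lambda$ and $\dive b=0$. Hence, as long as $d\le1/\Omega$,
\[
\frac{\dot d}d=\tilde n^\perp\cdot(\tilde n^\perp\cdot\nabla)b(t,z)+O(\Lambda d)=-\,n\cdot(n\cdot\nabla)v(t,z)+O(m^C/\Omega).
\]
The two leading terms cancel, and therefore
\[
\dot\Gamma^-/\Gamma^-=O(m^C/\Omega).
\]
It follows that $\Gamma^-=-\Gamma_0(1+O(m^C/\Omega))$. Then $d=|\Gamma^-|/(2\pi q)$ is comparable to $\Gamma_0/U$, which is much smaller than $1/\Omega$. By continuity these estimates hold on $[0,1]$.

\step{2}{The net circulation.}
By \eqref{eq:circ},
\[
\gamma:=\Gamma^++\Gamma^-=2\pi d^2\dot\theta+2\pi d\,D\cdot\tilde n.
\]
We have $|D|+|\dot d|\le C\Lambda d$ and $|\dot z^+-\dot z^-|\le CdU/\rho$, and thus $|\dot D|\le m^CdU$. Together with \eqref{eq:theta} this gives
\[
|\gamma|\le\frac{Cd^2U}\rho\le\frac{m^C}U,\qquad|\dot\gamma|\le\frac{Cd^2U^2}{\rho^2}+m^Cd^2U\le\frac{C\Gamma_0^2}{\rho^2}.
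\]
We conclude by Step 1 and $\Gamma_0^2\le2\pi/m$.
\end{proof}

We turn to the cores. By the previous lemmas, the quantities $1/d$, $|S_i|$, $|\dot S_i|$ and $\sup_{B_{2r}(z_i)}|\nabla^2a_i|$ are at most $U^C$. Moreover, $1/\omega_i$ and its time derivative are $O(U^Cr^2)$. Therefore
\begin{equation}\label{eq:H}
|H_i-\Id|+|\dot H_i|\le U^Cr^2.
\end{equation}

Let $\zeta_i^\circ$ and $w_i^\circ$ be defined as $\zeta_i$ and $w_i$, but with $H_i$ replaced by $\Id$. By radial symmetry, $w_i^\circ(x)$ is $K_0(x-z_i)$ times the integral of $\zeta_i^\circ-\eta_i$ over the disc of center $z_i$ and radius $|x-z_i|$. In particular:
\begin{itemize}
\item $w_i^\circ$ is supported in $\overline{B_\delta(z_i)}$, so the fields of different dipoles have disjoint supports;
\item $w_i^\circ=K_0*\zeta_i^\circ$ in $B_{\delta/2}(z_i)$, and this equals $K_0(x-z_i)$ when $|x-z_i|\ge r$;
\item $\|w_i^\circ\|^2\le C\log(1/r)$.
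\end{itemize}
By \eqref{eq:H}, the function $\zeta_i-\zeta_i^\circ$ is $O(U^Cr^2)$ in $L^1$ and $O(r^{-2})$ in $L^\infty$. Since $K$ maps $L^{4/3}$ to $L^2$ and $|K(x)|\le C/|x|$,
\begin{equation}\label{eq:circle}
\|w_i-w_i^\circ\|\le U^Cr,\qquad|w_i-w_i^\circ|\le U^Cr^2\quad\text{outside }B_{d/2}(z_i).
\end{equation}
Thus, for any real numbers $\alpha_i$,
\begin{equation}\label{eq:orth}
\Big\|\sum_i\alpha_iw_i\Big\|\le C\sqrt{m\log(1/r)}\,\max_i|\alpha_i|.
\end{equation}

\begin{lem}\label{lem:core}
For each $i$ there is a field $\beta_i$, affine in $x$ and with coefficients $O(r^{-C})$, such that
\[
\partial_t\zeta_i+\dive(\beta_i\zeta_i)=0,\qquad|u-\beta_i|\le U^Cr^2\quad\text{on }\mathcal D_i.
\]
\end{lem}
\begin{proof}
On $\mathcal D_i$ we have $w_i=K_0*\zeta_i+O(U^Cr^2)$, because $K-K_0$ is bounded near the origin. By \eqref{eq:circle}, the partner contributes $\Gamma_{i'}K_0(x-z_{i'})+O(U^Cr^2)$, and all the other vortices contribute $O(U^Cr^2)$. Hence
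\[
u=a_i+\Gamma_iK_0*\zeta_i+O(U^Cr^2)\qquad\text{on }\mathcal D_i.
\]

We drop the index $i$. By Kirchhoff's formula, an ellipse with unit vorticity and semi-axes $\ell_1,\ell_2$ along the coordinate axes induces the velocity $(-\ell_1x_2,\ell_2x_1)/(\ell_1+\ell_2)$ in its interior. For $\mathcal D$ this is $JN(x-z)/\tr N$, with $N=H^{1/2}$. Since $\det N=1$, the Cayley--Hamilton theorem gives
\[
\frac N{\tr N}=\frac{H+\Id}{\tr H+2}.
\]
Moreover, $\det H=1$ implies $\tr H=2+O(|H-\Id|^2)$. Therefore
\[
S+\omega\frac N{\tr N}=\frac\omega4\Big(H+\Id+\frac{4S}\omega\Big)+O(U^Cr^2)=\varpi H+O(U^Cr^2),
\]
where $\varpi=\frac\omega4\big(1+\sqrt{\det(\Id+4S/\omega)}\big)$. Expanding $a_i$ around $z$ and using \eqref{eq:pv}, we find
\[
u=\dot z+\varpi JH(x-z)+O(U^Cr^2)\qquad\text{on }\mathcal D.
\]

The field $JH(x-z)$ is divergence-free and tangent to $\partial\mathcal D$. Also, $\mathcal D=z+QB_r(0)$ with $Q=H^{-1/2}$ and $\det Q=1$. So the field
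\[
\beta=\dot z+\big(\varpi JH+\dot QQ^{-1}\big)(x-z)
\]
transports $\zeta$. The term containing $\dot Q$ is controlled by \eqref{eq:H}.
\end{proof}

\subsection{The residual}
\begin{proof}[Proof of Proposition \ref{prop:dip}]
By \eqref{eq:orth} and Lemmas \ref{lem:corr} and \ref{lem:circ}, the field \eqref{eq:u} satisfies
\begin{equation}\label{eq:close}
\|u-v\|^2\le Cm\Gamma_0^2\log(1/r)+C\|v'\|^2\le CA^5E\log\Lambda.
\end{equation}
In particular $\|u\|\le C\Lambda$. We estimate $\F(u)$ in four steps, uniformly in time.

\step{1}{Decomposition.}
We have $\partial_t\eta_i+\dive(\dot z_i\eta_i)=0$. By \eqref{eq:id} and Lemma \ref{lem:core},
\begin{equation}\label{eq:dtu}
\partial_tu=\partial_tb+\sum_i\dot\Gamma_iw_i+\sum_i\Gamma_i\PP\big(\eta_i\dot z_i^\perp-\zeta_i\beta_i^\perp\big).
\end{equation}
Since $\curl u=\curl b+\sum_i\Gamma_i(\zeta_i-\eta_i)$, we obtain $\F(u)=I_1+\dots+I_5$, where
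\begin{gather*}
I_1=\sum_i\dot\Gamma_iw_i,\qquad I_2=\sum_i\Gamma_i\PP\big(\zeta_i(u-\beta_i)^\perp\big),\qquad I_3=\PP(w^\perp\curl b),\\
I_4=-\PP\Big(u^\perp\sum_i\Gamma_i\eta_i\Big),\qquad I_5=\F(b)+\PP\sum_i\Gamma_i\eta_i\dot z_i^\perp.
\end{gather*}

\step{2}{The error terms.}
By \eqref{eq:orth} and Lemma \ref{lem:circ},
\[
\|I_1\|\le\frac{C\sqrt{\log(1/r)}}{\rho^2\sqrt m}.
\]
Since $\|\zeta_i\|\le1/r$, Lemma \ref{lem:core} gives $\|I_2\|\le U^Cr$.

For $I_3$ we write $w=\nabla^\perp\psi$ with $\psi=G*\curl w$. Then $w^\perp=-\nabla\psi$, and so $I_3=\PP(\psi\nabla\curl b)$. With obvious notation, the contribution of one dipole to $\psi$ is
\[
(\Gamma^++\Gamma^-)\,G*(\zeta^+-\eta^+)+\Gamma^-G*\big((\zeta^--\zeta^+)-(\eta^--\eta^+)\big).
\]
Since $G\in H^{1/2}(\T)$, we have $\|G(\cdot-x)-G(\cdot-x')\|\le C|x-x'|^{1/2}$. The probability densities $\zeta^\pm$ are supported within distance $2d$ of $z$, and $\eta^-$ is a translate of $\eta^+$ by a vector of length $d$. Hence $\|\psi\|\le m^CU^{-1/2}$ and $\|I_3\|\le m^CU^{-1/2}$.

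Finally, $|\Gamma^+\eta^++\Gamma^-\eta^-|\le m^C/U$ for each dipole, by Lemma \ref{lem:circ}. Thus $\|I_4\|\le m^C/U$.

\step{3}{The stress of the dipoles.}
By \eqref{eq:pv}, each dipole satisfies
\[
\Gamma^+\eta^+\dot z^++\Gamma^-\eta^-\dot z^-=\Gamma^+\eta^+b(z^+)+\Gamma^-\eta^-b(z^-)-\frac{\Gamma^+\Gamma^-}{2\pi}\,\frac{\eta^+-\eta^-}d\,\tilde n.
\]
The sum of the first two terms on the right is $O(m^C/U)$. In the last term we use
\[
\frac{\eta^+-\eta^-}d=-\tilde n^\perp\cdot\nabla\eta^++O(m^Cd),\qquad-\frac{\Gamma^+\Gamma^-}{2\pi}=\frac Em+O(m^C/\Omega),
\]
and $\tilde n=\tau+O(1/\Omega)$. Therefore
\begin{align*}
\big(\Gamma^+\eta^+\dot z^++\Gamma^-\eta^-\dot z^-\big)^\perp&=-\frac Em(\tau^\perp\cdot\nabla\eta^+)\tau^\perp+O(m^C/\Omega)\\
&=\frac Em\big(\dive(\eta^+\tau\otimes\tau)-\nabla\eta^+\big)+O(m^C/\Omega).
\end{align*}
Summing over the dipoles, we get in $L^2$
\[
\PP\sum_i\Gamma_i\eta_i\dot z_i^\perp=\PP\dive R^\sharp+O(m^C/\Omega).
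\]
On the other hand, \eqref{eq:work}, \eqref{eq:corr} and Lemma \ref{lem:corr} give
\[
\F(b)=-\PP\dive R-\PP\dive(R^\sharp-R^\flat)+O(m^C/\Omega).
\]
Hence $I_5=\PP\dive(R^\flat-R)+O(m^C/\Omega)$, and $\|I_5\|\le\Lambda^C\rho$. Together with Step 2 this proves
\begin{equation}\label{eq:resL2}
\sup_t\|\F(u)\|\le\Lambda^{-1}.
\end{equation}

\step{4}{Interpolation and smoothing.}
From now on $A$ is fixed. The functions $\zeta_i$ are normalized indicators of smoothly moving ellipses, so they belong to $C([0,1];H^{1/4}\cap L^4)$. By \eqref{eq:u} and \eqref{eq:dtu},
\[
\|\curl u\|_{H^{1/4}}+\|u\|_{W^{1,4}}+\|\partial_tu\|_{H^{1/4}}\le r^{-C}.
\]
Multiplication by a function of $W^{1,4}\subset C^{1/2}$ is bounded on $H^{1/4}$. By \eqref{eq:id} it follows that $\|\F(u)\|_{H^{1/4}}\le r^{-C}=\Lambda^{CA^5}$. Interpolating with \eqref{eq:resL2}, we find an absolute constant $s\in(0,1/4)$ such that
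\[
\sup_t\|\F(u)\|_{H^s}\le\Lambda^{-1/2}.
\]

Let $u_\e$ be a mollification of $u$ in space. It is smooth in $(t,x)$, because all the parameters of the construction are smooth in time. As $\e\to0$ we have, uniformly in time, $u_\e\to u$ in $W^{1,4}$, $\curl u_\e\to\curl u$ in $H^{1/4}$, and $\partial_tu_\e\to\partial_tu$ in $H^s$. Hence $\F(u_\e)\to\F(u)$ in $L^\infty((0,1);H^s)$. In view of \eqref{eq:close}, the field $u_\e$ has the required properties for small $\e$.
\end{proof}

\section{Limits of consistent approximations}
From now on $s>0$ is the constant of Proposition \ref{prop:dip}. We first combine the results of Sections 2 and 3.

\begin{prop}\label{prop:main}
Let $(\bar v,\bar R)$ be a strict subsolution with energy $\EE$ on $[0,T]$, and let $\e>0$. There is a smooth divergence-free field $u$, with the same mean as $\bar v$, such that
\[
\sup_{t\in[0,T]}\Big(\|u-\bar v\|_{H^{-1}}+\big|\|u\|^2-\EE\big|+\|\F(u)\|_{H^s}\Big)\le\e.
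\]
\end{prop}
\begin{proof}
The scaling $v\mapsto Tv(Tt,x)$, $R\mapsto T^2R(Tt,x)$ reduces the statement to $T=1$. Let $(v,R)$ be the family given by Proposition \ref{prop:small}. Since it is moderate, there is an integer $N$ such that the hypotheses of Proposition \ref{prop:dip} hold with $E=\lambda^{-1/2}$ and $\Lambda=\lambda^N$, for all large $\lambda$. The resulting field $u$ satisfies
\[
\|u-v\|^2\le C_0N\lambda^{-1/2}\log\lambda,\qquad\|\F(u)\|_{H^s}\le\lambda^{-N/3}.
\]
It remains to take $\lambda$ large.
\end{proof}

We can now describe the weak limits.

\begin{thm}\label{teo:weak}
Let $v\in C_w([0,T];L^2(\T))$ and $v_0=v(0)$. The following are equivalent.
\begin{itemize}
\item[(i)] The field $v$ is an admissible subsolution.
\item[(ii)] Some consistent approximation with datum $v_0$ converges to $v$ in $C([0,T];H^{-1})$.
\end{itemize}
If (i) holds and $0\le\nu_n\to0$ is any given sequence, the approximation can be chosen with these viscosities and in such a way that
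\begin{equation}\label{eq:extra}
\sup_{t\in[0,T]}\|f^n(t)\|_{H^s}\to0,\qquad\sup_{t\in[0,T]}\big|\|v^n(t)\|-\|v_0\|\big|\to0.
\end{equation}
\end{thm}
\begin{proof}
Assume (ii). The energy estimate for \eqref{eq:ns} gives
\[
\|v^n(t)\|\le\|v^n(0)\|+\int_0^T\|f^n\|\de t=\|v_0\|+o(1).
\]
Along a subsequence, $(v^n-v)\otimes(v^n-v)$ converges weakly-$*$ to a bounded family $R(t)$ of positive semidefinite measures. Then $v^n\otimes v^n$ converges to $v\otimes v+R$. Passing to the limit in \eqref{eq:ns} and in the bound above, we obtain (i).

Assume (i). Lemma \ref{lem:moll} and Proposition \ref{prop:main} give smooth fields $u^k$ such that, uniformly in time,
\[
\|u^k-v\|_{H^{-1}}\to0,\qquad\|u^k\|\to\|v_0\|,\qquad\|\F(u^k)\|_{H^s}\to0.
\]
At $t=0$ we have weak convergence and convergence of the norms, so $u^k(0)\to v_0$ in $L^2$. Choose $k(n)\to\infty$ so slowly that $\nu_n\sup_t\|\Delta u^{k(n)}\|_{H^s}\to0$. Then $v^n=u^{k(n)}$ solves \eqref{eq:ns} with $f^n=\F(v^n)-\nu_n\Delta v^n$, and \eqref{eq:extra} holds.
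\end{proof}

Our main theorem describes the strong limits.

\begin{thm}\label{teo:strong}
Let $v\in C([0,T];L^2(\T))$ and $v_0=v(0)$. The following are equivalent.
\begin{itemize}
\item[(i)] The field $v$ is a weak solution of \eqref{eq:eu} and satisfies \eqref{eq:cons}.
\item[(ii)] Some consistent approximation with datum $v_0$ converges to $v$ in $C([0,T];L^2)$.
\end{itemize}
If (i) holds, the viscosities $0\le\nu_n\to0$ can be prescribed, and one can have $f^n\to0$ in $L^\infty((0,T);H^s)$.
\end{thm}
\begin{proof}
We prove the two implications separately.

\step{1}{Conservative solutions are limits.}
Assume (i), and let $v^n$ be given by Theorem \ref{teo:weak}, so that \eqref{eq:extra} holds. We have
\begin{equation}\label{eq:polar}
\|v^n-v\|^2=\|v^n\|^2-\|v\|^2-2\int_{\T}(v^n-v)\cdot v\de x.
\end{equation}
The difference of the first two terms on the right tends to zero uniformly in time, by \eqref{eq:cons} and \eqref{eq:extra}. So does the integral. Indeed, $v^n-v$ is bounded in $L^2$ and tends to zero uniformly in $H^{-1}$, while the set $\{v(t):0\le t\le T\}$ is compact in $L^2$.

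\step{2}{Limits are conservative.}
This implication is essentially known \cite{LMP,JLLN}, and we recall the argument. Assume (ii). Clearly $v$ is a weak solution. If $\nu_n>0$, the vorticity equation gives
\[
\frac{\de}{\de t}\|\omega^n\|^2+\nu_n\|\nabla\omega^n\|^2\le\nu_n^{-1}\|f^n\|^2.
\]
We multiply by $\nu_nt$, integrate, and use the energy balance:
\[
\int_0^Tt\,\|\nu_n\Delta v^n\|^2\de t\le\nu_n\int_0^T\|\omega^n\|^2\de t+T\int_0^T\|f^n\|^2\de t\le C.
\]
Thus $\nu_n\Delta v^n\rightharpoonup0$ in $L^2((t_0,T)\times\T)$ for every $t_0>0$. This is trivially true also when $\nu_n=0$. Since $v^n$ converges strongly,
\[
\nu_n\int_{t_0}^T\|\nabla v^n\|^2\de t=-\int_{t_0}^T\!\!\int_{\T}\nu_n\Delta v^n\cdot v^n\de x\de t\to0.
\]
Passing to the limit in the energy balance, we find that $\|v(t)\|$ is constant on $[t_0,T]$. By continuity it is constant on $[0,T]$.
\end{proof}

As an example, let $v_0=(\operatorname{sign}\sin2\pi x_2,0)$ be the flat vortex sheet. Without force, the Navier--Stokes solutions with this datum solve the heat equation. They therefore select the stationary solution; compare \cite{BTW}.

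\begin{cor}
For this datum and some $T>0$, infinitely many different weak solutions of \eqref{eq:eu} are strong limits in $L^2((0,T)\times\T)$ of consistent approximations. The viscosities can be prescribed, and the forces tend to zero in $L^\infty((0,T);H^s)$.
\end{cor}
\begin{proof}
By \cite{Sz}, for some $T>0$ there are infinitely many weak solutions with this datum such that $\|v(t)\|=\|v_0\|$ for a.e.\ $t\in(0,T)$. We apply Theorem \ref{teo:weak} to their weakly continuous representatives, and then use \eqref{eq:polar} and dominated convergence.
\end{proof}

\section{Controllability by small forces}
A force $f$ can change the $L^2$ norm and the mean of the velocity by at most $\int\|f\|\de t$. We show that there are no other obstructions.

\begin{thm}\label{teo:control}
Let $v_0$ and $v_1$ be smooth divergence-free fields on $\T$ with the same mean and with $\|v_0\|=\|v_1\|$. For every $\e>0$ there are $T>0$ and a smooth solution of the forced Euler equations
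\[
\partial_tv+(v\cdot\nabla)v+\nabla p=f,\qquad\dive v=0,
\]
such that $v(0)=v_0$, $v(T)=v_1$ and $\int_0^T\|f(t)\|\de t\le\e$.
\end{thm}
\begin{proof}
The time $T$ constructed below can be taken the same for all translates of $v_1$. By a Galilean transformation we may therefore assume that the means vanish. Fix $\alpha>0$.

\step{1}{A subsolution joining the two states.}
Let $y$ be the smooth solution of the unforced Navier--Stokes equations with viscosity $\nu$ and datum $v_0$. We have
\[
\|y(t)\|\le e^{-4\pi^2\nu t}\|v_0\|,\qquad\|\nabla y(t)\|\le\|\nabla v_0\|.
\]
Let $\chi(t)\in[0,1]$ be smooth, equal to $1$ for $t\le T/2-2$ and to $0$ for $t\ge T/2-1$, with $|\chi'|\le2$. Then $\chi y$ solves \eqref{eq:er} with the stress
\[
S=-\nu\chi(\nabla y+\nabla y^T)+(\chi-\chi^2)\,y\otimes y-\chi'\,\mathcal Ry.
\]
Taking $\nu$ small and then $T$ large, we obtain $\sup_t\|S\|_{L^1}\le\alpha$.

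We repeat this construction with the datum $-v_1$, and apply the symmetry
\[
(v,R)(t)\mapsto(-v,R)(T-t)
\]
of \eqref{eq:er}. The two solutions have disjoint supports in time. Their sum is a smooth solution $(\bar v,S)$ of \eqref{eq:er} with
\[
\bar v(0)=v_0,\qquad\bar v(T)=v_1,\qquad\|\bar v(t)\|\le\|v_0\|,\qquad\|S(t)\|_{L^1}\le\alpha.
\]
The matrix $S+\sqrt{\alpha^2+|S|^2}\,\Id$ is positive definite, and the integral of its trace is at most $6\alpha$. Adding $c(t)\Id$ for a suitable smooth $c\ge0$, we obtain a strict subsolution $(\bar v,\bar R)$ with energy $\|v_0\|^2+6\alpha$.

\step{2}{Matching the end points.}
By Proposition \ref{prop:main} and the identity \eqref{eq:polar}, there is a smooth mean-zero field $u$ with
\[
\int_0^T\|\F(u)\|\de t\le\alpha,\qquad\|u(0)-v_0\|^2\le7\alpha,\qquad\|u(T)-v_1\|^2\le7\alpha.
\]
Let $\vartheta$ be smooth and nonincreasing, with $\vartheta(0)=1$ and $\vartheta=0$ on $[1,\infty)$. For small $t_0>0$ set
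\[
v(t)=u(t)+\vartheta\Big(\frac t{t_0}\Big)\big(v_0-u(0)\big)+\vartheta\Big(\frac{T-t}{t_0}\Big)\big(v_1-u(T)\big).
\]
Then $v(0)=v_0$ and $v(T)=v_1$. The nonlinear term changes by a bounded amount, on a set of times of measure at most $2t_0$. Hence
\[
\int_0^T\|\F(v)\|\de t\le\alpha+2\sqrt{7\alpha}+O(t_0).
\]
We take $f=\F(v)$, and choose first $\alpha$ and then $t_0$ small.
\end{proof}

In particular, no smooth non-constant steady flow on $\T$ is Lyapunov stable in $L^2$ with respect to forces that are small in $L^1_tL^2_x$.

\subsection*{Concluding remarks}
Our forces tend to zero, but they are not identically zero. We do not characterize the limits of (ES), (VV) or (VB) separately. Theorem \ref{teo:strong} shows that any property of their strong limits, beyond the equations and the conservation of the energy, must come from information that is finer than consistency in $L^2$. The control of the vorticity used in \cite{CS,CCS} is information of this kind.

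A weak solution that loses energy is reached in Theorem \ref{teo:weak} only weakly, and by Theorem \ref{teo:strong} this cannot be improved. In our approximations the missing energy is stored in small scales and is not dissipated by the viscosity.

The exponent $s$ that we obtain is very small. It would be interesting to know for which $s$ the two characterizations remain true.

\end{document}
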